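\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The constant in the comparison of $\gamma$ and $\gamma_+$]
{Analytic capacity and positive measures: the constant in Tolsa's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that $\gamma(E)\leq700\,\gamma_+(E)$ for every compact set
$E\subset\C$, where $\gamma$ is analytic capacity and $\gamma_+$ is its version
for positive measures. The proof uses no $T(b)$ or $T(1)$ theorem. For real
distributions we obtain the optimal constant, which is $1$: the Lipschitz
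harmonic capacity equals its positive version, in every dimension. For $\gamma$
itself the constant is at least $2/\sqrt3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\C$ be compact. Its {\em analytic capacity}, introduced by Ahlfors
\cite{Ah}, is
$$\gamma(E)=\sup|f'(\infty)|,\qquad f'(\infty)=\lim_{z\to\infty}zf(z),$$
where $f$ ranges over the analytic functions on $\C\setminus E$ with $|f|\leq1$
and $f(\infty)=0$. It vanishes exactly when $E$ is removable for bounded
analytic functions. The {\em capacity $\gamma_+$} is
$$\gamma_+(E)=\sup\Bigl\{\mu(E):\ \mu\geq0,\ \operatorname{supp}\mu\subset E,\
\Bigl\|\frac1z*\mu\Bigr\|_{L^\infty(\C)}\leq1\Bigr\}.$$
Clearly $\gamma_+\leq\gamma$. Tolsa \cite{To2} proved that
\begin{equation}\label{tolsa}
\gamma(E)\leq A\,\gamma_+(E)
\end{equation}
for some absolute constant $A$. From this he obtained the solution of
Painlev\'e's problem in terms of curvature of measures, and the semiadditivity
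of $\gamma$.

The known proofs of \eqref{tolsa} go through a $T(b)$ theorem for non-doubling
measures of the type proved by Nazarov, Treil and Volberg; see \cite{NTV},
\cite{To3}, \cite{FV}. As far as we know, no numerical value of $A$ has been
given. Our main result provides one.

\begin{theorem}\label{main}
For every compact set $E\subset\C$,
$$\gamma(E)\leq700\,\gamma_+(E).$$
\end{theorem}

The proof does not assume \eqref{tolsa}, and it needs no $L^2$ theory of
singular integrals. It also makes explicit the description of non-removable sets
by the curvature $c^2(\mu)$, whose definition is recalled in Section
\ref{back}.

\begin{corollary}\label{curv}
Every compact set $E\subset\C$ supports a positive measure $\mu$ such that
$\mu(B(x,r))\leq r$ for all discs, $c^2(\mu)\leq6\mu(E)$, and
$\mu(E)\geq\gamma(E)/700$.
\end{corollary}

The strongest conceivable form of \eqref{tolsa} is the equality
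$\gamma=\gamma_+$. A function competing for $\gamma(E)$ is the Cauchy transform
of a complex distribution. So there are two steps from $\gamma$ to $\gamma_+$:
from complex distributions to real ones, and from real distributions to positive
measures. We show that the second step loses nothing, while the first one does
lose.

For $n\geq2$ and $E\subset\R^n$ compact, the {\em Lipschitz harmonic capacity}
of Paramonov \cite{Pa} is, up to normalization,
$$\kappa(E)=\sup\Bigl\{|\langle T,1\rangle|:\ \operatorname{supp}T\subset E,\
\Bigl\|\frac{x}{|x|^n}*T\Bigr\|_{L^\infty(\R^n)}\leq1\Bigr\},$$
where $T$ ranges over real distributions. Allowing only positive measures gives
$\kappa_+(E)$. For $n=2$ we have $\kappa_+=\gamma_+$, and $\kappa$ is the version
of $\gamma$ for real distributions. The comparability of $\kappa$ and $\kappa_+$
follows from \eqref{tolsa} in the plane, and is a theorem of Volberg \cite{Vo} in
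higher dimensions.

\begin{theorem}\label{real}
For every $n\geq2$ and every compact set $E\subset\R^n$,
$$\kappa(E)=\kappa_+(E).$$
In particular, if $T$ is a real distribution supported on a compact set
$E\subset\C$ and $\|\frac1z*T\|_\infty\leq1$, then
$|\langle T,1\rangle|\leq\gamma_+(E)$.
\end{theorem}

\begin{theorem}\label{lower}
If \eqref{tolsa} holds for all finite unions of disjoint segments, then
$A\geq2/\sqrt3$.
\end{theorem}

Thus the best constant in \eqref{tolsa} lies between $2/\sqrt3=1.154\ldots$ and
$700$. We have not been able to determine it.

Let us mention some related recent work. Zhong \cite{Zh} proved that
$\gamma(E\cup F)\leq\gamma(E)+\gamma(F)$ when one of the two sets is connected,
and Sarkar \cite{Sa} proved that $\gamma$ is strongly subadditive on all compact
sets. This settles the best constant in the semiadditivity of $\gamma$, but it
does not compare $\gamma$ with $\gamma_+$, and we do not use it.
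Mart\'in-Ag\"uera and Prat \cite{MP} obtained an equality like that of Theorem
\ref{real} for fractional caloric capacities, whose kernels are positive.

Several ideas below are borrowed. Passing to an intermediate scale, and using
the inequality to be proved on the resulting pieces, comes from \cite{MTV} and
\cite{To2}. The use of the Hahn--Banach theorem goes back at least to Davie and
{\O}ksendal \cite{DO}, and exponentiating a function whose real part is bounded
below is the classical way to build peak functions. Lemma \ref{bal} is a variant
of partial balayage, which Ouyang, Spector and Stockdale \cite{OSS} used in place
of the Calder\'on--Zygmund decomposition. Lemma \ref{weak} is an explicit form of
an estimate of \cite{To1}. Obstacle problems, on which Theorem \ref{real} rests,
were applied to removability by Kilpel\"ainen and Zhong \cite{KZ}.

The paper is arranged as follows. Section \ref{back} collects the classical facts
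that we need, and Section \ref{outline} explains the strategy. Section
\ref{prelim} contains two preliminary lemmas. The two Main Lemmas are proved in
Sections \ref{first} and \ref{second}, and they are combined in Section
\ref{proof} to give Theorem \ref{main}. Sections \ref{secreal} and \ref{seclower}
contain the proofs of Theorems \ref{real} and \ref{lower}.

\section{Notation and background}\label{back}

Area is denoted by $m$, and a function $\nu$ is identified with the measure
$\nu\,dm$. We write $\|\nu\|$ for the total variation. If $B=B(x,r)$ is an open
disc, then $aB=B(x,ar)$. We set
$$\CC\nu(z)=\int\frac{d\nu(\xi)}{z-\xi},\qquad D=\frac1\pi\,\bar\partial,$$
so that $D\CC\nu=\nu$. For real $\vphi$ we have $|D\vphi|=|\nabla\vphi|/2\pi$.

Let $\nu$ be a bounded function with compact support. Then $\CC\nu$ is continuous
and vanishes at $\infty$, and for every finite measure $\mu$ Fubini's theorem
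gives
\begin{equation}\label{fub}
\int\CC\nu\,d\mu=-\int\CC\mu\,d\nu.
\end{equation}
Hence, for $K$ compact and $t>0$,
\begin{equation}\label{easy}
\re\CC\nu\geq t\ \text{ on }K\quad\Longrightarrow\quad\gamma_+(K)\leq\|\nu\|/t.
\end{equation}
The Ahlfors--Beurling inequality \cite{AB} states that
$|\CC\chi_S|\leq(\pi m(S))^{1/2}$ for bounded measurable sets $S$. Taking
$\mu=\chi_S$ in \eqref{fub}, with $S=\{\re\CC\nu<-t\}$, we get
\begin{equation}\label{area}
m\{\re\CC\nu<-t\}\leq\pi\|\nu\|^2/t^2.
\end{equation}
If $\mu\geq0$ and $\|\CC\mu\|_\infty\leq1$, then integration of $\CC\mu$ over
circles shows that
\begin{equation}\label{growth}
\mu(B(x,r))\leq r\qquad\text{for all }x\in\C,\ r>0.
\end{equation}

Let $c(x,y,z)$ be the inverse of the radius of the circle through $x,y,z$ (zero
if the points are collinear or not distinct). The {\em curvature} of a positive
measure is $c^2(\sigma)=\iiint c(x,y,z)^2\,d\sigma\,d\sigma\,d\sigma$. We shall
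use the identity of Melnikov and Verdera \cite{Me}, \cite{MV} only for bounded
integrable functions $\sigma\geq0$. For these all the integrals converge
absolutely, and the identity reads
\begin{equation}\label{mv}
\int|\CC\sigma|^2\,d\sigma=\frac16\,c^2(\sigma).
\end{equation}
So the left side is an increasing and superadditive function of $\sigma$.

Finally we recall Vitushkin's localization estimate \cite{Vi}. Let
$f\in L^\infty(\C)$ be analytic outside a compact set $E$, with $|f|\leq1$, and
let $\vphi\in C^\infty$ be supported on a closed disc $\Delta$ of radius $R$.
Then
\begin{equation}\label{loc}
\Bigl|\int f\,D\vphi\,dm\Bigr|\leq
\bigl(\|\vphi\|_\infty+2\pi R\,\|D\vphi\|_\infty\bigr)\,\gamma(E\cap\Delta).
\end{equation}
Indeed, $F=\vphi f-\CC(fD\vphi)$ satisfies $DF=\vphi\,Df$, so it is analytic
outside $E\cap\Delta$. It is bounded by the expression in parentheses, and
$F'(\infty)=-\int fD\vphi\,dm$.

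\section{Outline of the arguments for the proof of Theorem \ref{main}}
\label{outline}

Let $g$ and $\psi$ be Lipschitz functions which are analytic near $\infty$, with
$g(\infty)=0$ and $\psi(\infty)=1$. By Stokes' theorem,
$g'(\infty)=\int D(\psi g)\,dm$. If $|g|\leq1$, it follows that
\begin{equation}\label{basic}
|g'(\infty)|\leq\|D\psi\|+\int|\psi|\,|Dg|\,dm.
\end{equation}
The First Main Lemma provides, for any compact set $K$, a bounded function $\psi$
which is very small on $K$ and has $\|D\psi\|\lesssim\gamma_+(K)$. This is what
replaces the $T(b)$ theorem. The function $\psi$ is the exponential of a Cauchy
transform whose real part is bounded below on the whole plane. By duality, the
existence of such a transform is a statement about positive measures only, and
for these we can use \eqref{mv}.

A function $f$ competing for $\gamma(E)$ cannot play the role of $g$, because we
have no bound for $\|Df\|$. The Second Main Lemma replaces $f$ by a smoothed
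function $g$. Most of $Dg$ lies on a set $K$ with
$\gamma_+(K)\lesssim\gamma_+(E)$, and $\|Dg\|$ is controlled by the analytic
capacities of some pieces of $E$. If $A$ is the best constant in a suitable class
of sets, this gives $\|Dg\|\lesssim A\gamma_+(E)$. Since $\psi$ is small on $K$,
inequality \eqref{basic} then yields $A\leq593+A/10$.

\section{Two preliminary lemmas}\label{prelim}

In this section $\sigma\geq0$ and $\nu$ are bounded functions with compact
support, and $\nu$ is complex valued.

\begin{lemma}\label{bal}
Suppose that $\lambda\|\sigma\|>\|\nu\|$. There are a Borel set $\Omega$ and a
Borel function $b$ such that
$$|b|\leq\lambda,\qquad\int|b|\,d\sigma\leq\|\nu\|,\qquad
\lambda\,\sigma(\Omega)\leq\|\nu\|,$$
and $\CC(b\sigma)=\CC\nu$ a.e.\ on $\C\setminus\Omega$.
\end{lemma}

\begin{proof}
Consider the complex functions $u\in L^2_{loc}(\C)$ with $\nabla u\in L^2(\C)$,
and let $u_\sigma$ be the mean of $u$ with respect to $\sigma$. They form a
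Hilbert space $\mathcal H$ with norm $(\|\nabla u\|_2^2+|u_\sigma|^2)^{1/2}$. Put
$$J(u)=\frac12\int|\nabla u|^2\,dm+\lambda\int|u|\,d\sigma-\re\int\bar u\,d\nu.$$
Poincar\'e's inequality on a disc containing both supports gives
$$J(u)\geq\tfrac12\|\nabla u\|_2^2-C\|\nabla u\|_2+
(\lambda\|\sigma\|-\|\nu\|)\,|u_\sigma|,$$
with $C$ independent of $u$. Thus $J$ is convex, continuous and coercive, and it
has a minimizer $u$. Let $\Omega=\{u\neq0\}$. By the usual description of the
subdifferential of the $L^1(\sigma)$ norm, there is a function $b$, with
$|b|\leq\lambda$ and $b=\lambda u/|u|$ on $\Omega$, such that
\begin{equation}\label{el}
\int\nabla u\cdot\nabla\bar v\,dm+\int b\,\bar v\,d\sigma=\int\bar v\,d\nu
\qquad\text{for all }v\in\mathcal H.
\end{equation}
So $\Delta u=b\sigma-\nu$ and $u\in W^{2,2}_{loc}$. In particular, $\nabla u=0$
and $b\sigma=\nu$ a.e.\ outside $\Omega$.

The function $4\pi\,\partial u-\CC(b\sigma-\nu)$ is entire. It is the sum of a
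function in $L^2(\C)$ and a function vanishing at $\infty$, so it is zero. Hence
$\CC(b\sigma)=\CC\nu$ a.e.\ outside $\Omega$.

Now take $v=u/(|u|^2+\delta^2)^{1/2}$ in \eqref{el}. Since $v$ is the gradient of
a convex function evaluated at $u$, we have
$\re(\nabla u\cdot\nabla\bar v)\geq0$. Letting $\delta\to0$ we obtain
$\lambda\sigma(\Omega)\leq|\nu|(\Omega)$. Therefore
$\int|b|\,d\sigma=\lambda\sigma(\Omega)+|\nu|(\C\setminus\Omega)\leq\|\nu\|$.
\end{proof}

\begin{lemma}\label{weak}
If $\re\CC\nu\geq1$ holds $\sigma$-a.e., then
$$\|\sigma\|^3\leq27\,\|\nu\|^2\int|\CC\sigma|^2\,d\sigma.$$
\end{lemma}

\begin{proof}
We may assume $\sigma\neq0$, and then $\nu\neq0$. Apply Lemma \ref{bal} with
$\lambda=3\|\nu\|/\|\sigma\|$. Let $\sigma_1=\sigma\chi_{\C\setminus\Omega}$ and
$\sigma_2=\sigma\chi_\Omega$, so that $\|\sigma_1\|\geq\frac23\|\sigma\|$. Write
$X=\int|\CC\sigma|^2d\sigma$ and $X_i=\int|\CC\sigma_i|^2d\sigma_i$. By
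\eqref{mv}, $X_1+X_2\leq X$. Using
$|\CC\sigma_1|^2\leq2|\CC\sigma|^2+2|\CC\sigma_2|^2$ on $\Omega$, we get
$$\int|\CC\sigma_1|^2\,d\sigma\leq X_1+2X+2X_2\leq4X.$$
Also, $\int|b|^2d\sigma\leq\lambda\|\nu\|$. By \eqref{fub} and the
Cauchy--Schwarz inequality,
$$\frac23\|\sigma\|\leq\re\int\CC(b\sigma)\,d\sigma_1
=-\re\int b\,\CC\sigma_1\,d\sigma\leq2\,(\lambda\|\nu\|X)^{1/2}.$$
Squaring gives the lemma.
\end{proof}

\section{The First Main Lemma}\label{first}

\begin{lemma}[\bf First Main Lemma]\label{main1}
Let $K\subset\C$ be compact and let $s>\gamma_+(K)$. There is a function
$\psi\in C^\infty(\C)$, analytic near $\infty$ and with $\psi(\infty)=1$, such
that
\begin{itemize}
\item[(a)] $|\psi|\leq1.4$ on $\C$,
\item[(b)] $|\psi|\leq e^{-12}$ on $K$,
\item[(c)] $\|D\psi\|\leq210\,s$.
\end{itemize}
\end{lemma}

We shall apply the next duality statement twice. Here $\infty\cdot0=0$.

\begin{lemma}\label{hb}
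Let $K$ be compact, $a>0$ and $0<\ve\leq\infty$. Suppose that
$$\mu(K)-\ve\,\mu(\C\setminus K)<a$$
for all finite positive measures $\mu$ on $\C$ with $\|\CC\mu\|_\infty\leq1$.
Then there is $\nu\in C_c^\infty(\C)$ with $\|\nu\|\leq a$ such that
$\re\CC\nu>1$ on $K$ and $\re\CC\nu>-\ve$ on $\C$.
\end{lemma}

\begin{proof}
In the space of real continuous functions vanishing at $\infty$, consider the
convex sets
$$\mathcal S=\{\re\CC\nu:\nu\in C_c^\infty,\ \|\nu\|\leq a\},\qquad
\mathcal O=\{u:\ u>1\text{ on }K,\ u>-\ve\text{ on }\C\}.$$
The second one is open and non-empty. If they are disjoint, there is a finite
real measure $\mu\neq0$ with
$$\sup_{u\in\mathcal S}\int u\,d\mu\leq\inf_{u\in\mathcal O}\int u\,d\mu.$$
The left side equals $a\|\CC\mu\|_\infty$, by \eqref{fub}. Since $\mathcal O$ is
stable under addition of non-negative functions, $\mu$ must be positive. The
right side then equals $\mu(K)-\ve\mu(\C\setminus K)$. So
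$0<\|\CC\mu\|_\infty<\infty$, and $\mu/\|\CC\mu\|_\infty$ violates the
hypothesis.
\end{proof}

With $\ve=\infty$, this says that for every $s>\gamma_+(K)$ there is
\begin{equation}\label{dual}
\nu\in C_c^\infty(\C)\quad\text{with}\quad\|\nu\|\leq s\quad\text{and}\quad
\re\CC\nu>1\text{ on }K.
\end{equation}

\begin{proof}[Proof of the First Main Lemma]
Take $\nu$ as in \eqref{dual} and let $U=\{\re\CC\nu>1\}$. This is a bounded open
set containing $K$. Let $\mu$ be a finite positive measure on $\C$ with
$\|\CC\mu\|_\infty\leq1$, and let $\mu'$ be its convolution with a smooth
probability density supported in a small disc about $0$. Then
$\|\CC\mu'\|_\infty\leq1$, $\|\mu'\|=\|\mu\|$ and $\mu'(U)\geq\mu(K)$. For
$\sigma=\mu'\chi_U$, identity \eqref{mv} gives
$$\int|\CC\sigma|^2\,d\sigma\leq\int|\CC\mu'|^2\,d\mu'\leq\|\mu\|.$$
So $\mu(K)^3\leq27s^2\|\mu\|$, by Lemma \ref{weak}. With $\ve=1/36$ we deduce
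$$\mu(K)-\ve\mu(\C\setminus K)\leq
\max_{x\geq0}\Bigl((1+\ve)x-\frac{\ve x^3}{27s^2}\Bigr)
=\frac{2(1+\ve)^{3/2}}{\ve^{1/2}}\,s<12.51\,s.$$
By Lemma \ref{hb} there is $\nu_1\in C_c^\infty$ with $\|\nu_1\|\leq12.51\,s$,
$\re\CC\nu_1>1$ on $K$ and $\re\CC\nu_1>-1/36$ on $\C$. Define
$$\psi=\exp(-12\,\CC\nu_1).$$
Then (b) holds, and $|\psi|\leq e^{1/3}<1.396$ everywhere. Since
$D\psi=-12\,\psi\,\nu_1$, we have
$\|D\psi\|\leq12\cdot1.396\cdot12.51\,s<210\,s$.
\end{proof}

\section{The Second Main Lemma}\label{second}

\begin{lemma}[\bf Second Main Lemma]\label{main2}
Let $E\subset\C$ be compact and let $s>\gamma_+(E)$. Let $f$ be analytic on
$\C\setminus E$, with $|f|\leq1$ and $f(\infty)=0$. There are a compact set $K$,
finitely many closed discs $\Delta_j$, and a Lipschitz function $g$, with
$|g|\leq1$ on $\C$ and $g=f$ near $\infty$, such that
\begin{itemize}
\item[(a)] $\gamma_+(K)<1.62\,s$,
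\item[(b)] $\sum_j\gamma_+(E\cap\Delta_j)\leq500\,s$,
\item[(c)] $\int_{\C\setminus K}|Dg|\,dm\leq180\,s$,
\item[(d)] $\|Dg\|\leq31\sum_j\gamma(E\cap\Delta_j)+172\,s$.
\end{itemize}
\end{lemma}

We extend $f$ by zero on $E$. By \eqref{dual}, there is $\nu\in C_c^\infty$ with
$\|\nu\|\leq s$ and $\re\CC\nu>1$ on $E$. We set
$$\omega=|\nu|\,dm,\qquad\theta=\frac1{80},\qquad K=\{\re\CC\nu\geq0.62\}.$$
The set $K$ is compact, and (a) follows from \eqref{easy}.

\subsection{Heavy and light points}

We attach a radius $r(x)>0$ to each $x\in E$. We say that $x$ is {\bf heavy} if
$\omega(B(x,r))>\theta r$ for some $r>0$, and in this case $r(x)$ is any such
$r$. Otherwise $x$ is {\bf light}, and its radius is given by the next lemma.

\begin{lemma}\label{light}
If $x\in E$ is light, there is a disc $B=B(x,r)$ such that
\begin{equation}\label{pieces}
\gamma_+(E\cap\overline{4B})\leq500\,\omega(B)\qquad\text{and}\qquad
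m(4B\setminus K)\leq50\,\pi r\,\omega(B).
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega(t)=\omega(B(x,t))$, so that $\omega(t)\leq\theta t$ for all $t>0$.
The function
$$T(t)=\re\int_{|y-x|\geq t}\frac{d\nu(y)}{x-y}$$
is continuous, exceeds $1$ for small $t$ and vanishes for large $t$. Choose $t_0$
with $T(t_0)=0.87$. Let $r$ be a point of $[t_0/6,\infty)$ at which
$\omega(t)/t^{3/2}$ attains its maximum over this interval, and put $B=B(x,r)$.
Then
\begin{equation}\label{doub}
\omega(6B)\leq6^{3/2}\omega(B)\leq15\,\omega(B),
\end{equation}
and $\omega(t)\leq\theta t^{3/2}r^{-1/2}$ for $t\geq t_0$. We use the last bound
for $t<r$, and the bound $\omega(t)\leq\theta t$ for $t\geq r$. This gives
$$|T(6r)-T(t_0)|\leq\frac{\omega(6r)}{6r}+
\int_{t_0}^{6r}\frac{\omega(t)}{t^2}\,dt\leq(3+\log6)\,\theta.$$

Split $\nu=\nu'+\nu''$, where $\nu'=\nu\chi_{6B}$. Thus $\re\CC\nu''(x)=T(6r)$.
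Let $k(t)=4r/(t(t-4r))$. For $z\in\overline{4B}$,
\begin{align*}
|\CC\nu''(z)-\CC\nu''(x)|&\leq\int_{\C\setminus6B}k(|y-x|)\,d\omega(y)\\
&\leq\theta\Bigl(6r\,k(6r)+\int_{6r}^\infty k(t)\,dt\Bigr)=(2+\log3)\,\theta.
\end{align*}
Since $(5+\log18)\,\theta<0.1$, we conclude that
$$0.77<\re\CC\nu''<0.97\qquad\text{on }\overline{4B}.$$

Consequently $\re\CC\nu'>0.03$ on $E\cap\overline{4B}$, and the first inequality
in \eqref{pieces} follows from \eqref{easy} and \eqref{doub}. On $4B\setminus K$
we have $\re\CC\nu'<-0.15$. By \eqref{area} and \eqref{doub},
$$m(4B\setminus K)\leq\frac{\pi\,\omega(6B)^2}{0.15^2}
\leq\frac{\pi\cdot6\theta r\cdot15\,\omega(B)}{0.15^2}=50\,\pi r\,\omega(B).$$
\end{proof}

\subsection{The discs $\Delta_j$ and the proof of (b)}

Cover $E$ by finitely many discs $B(x,r(x)/10)$, $x\in E$. Go through the
corresponding discs $B(x,r(x))$ in order of decreasing radius, and keep a disc if
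it is disjoint from those already kept. We obtain disjoint discs
$B_j=B(x_j,r_j)$, with $r_1\geq r_2\geq\cdots$, such that
\begin{equation}\label{cover}
E\subset\bigcup_j2.1B_j\qquad\text{and}\qquad\sum_j\omega(B_j)\leq s.
\end{equation}
Let $H$ and $L$ be the sets of indices $j$ for which $x_j$ is heavy and light,
respectively. The discs of the Second Main Lemma are $\Delta_j=\overline{4B_j}$,
$j\in L$. Property (b) follows from \eqref{pieces} and \eqref{cover}.

\subsection{The construction of $g$}

For $j\in L$, let $\vphi_j$ be equal to $1$ on $2.1B_j$, to $0$ outside $3B_j$,
and affine in $|z-x_j|$ in between. Put
$$\Phi_j=\max\{\vphi_i:i\in L,\ i\leq j\},\qquad\beta_j=\Phi_j-\Phi_{j-1},$$
where the maximum of the empty family is $0$. Then $\beta_j\geq0$, $\beta_j$
vanishes outside $3B_j$, and $\Phi:=\sum_{j\in L}\beta_j=\max_{j\in L}\vphi_j$.
Because the radii decrease, $\Phi_j$ and $\Phi_{j-1}$ are Lipschitz with constant
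$1/(0.9r_j)$. Hence
$$|D\beta_j|\leq\frac1{0.9\,\pi r_j}.$$

Consider the probability density $\rho_r(z)=\frac2{\pi r^2}(1-|z|^2/r^2)_+$.
Direct computation gives
\begin{equation}\label{rho}
\|D\rho_r\|=\frac4{3\pi r},\qquad
\CC\rho_r(z)-\frac1z=-\frac{(1-|z|^2/r^2)_+^2}{z},\qquad
\Bigl\|\CC\rho_r-\frac1z\Bigr\|=\frac{16\pi r}{15}.
\end{equation}
Let $f_j=f*\rho_{r_j}$ and
$$\tilde f=(1-\Phi)f+\sum_{j\in L}\beta_jf_j.$$
This is a convex combination, so $|\tilde f|\leq1$. On the open set
$W=(\C\setminus E)\cup\bigcup_{j\in L}2.1B_j$ the function $\tilde f$ is locally
Lipschitz, and
$$D\tilde f=\sum_{j\in L}\bigl(\beta_jDf_j+(f_j-f)D\beta_j\bigr)
\qquad\text{a.e.\ on }W.$$
Indeed, $Df=0$ outside $E$, and $\Phi\equiv1$ on the discs $2.1B_j$, $j\in L$.

For $j\in H$, let $\tau_j$ be equal to $0$ on $2.1B_j$, to $1$ outside $2.2B_j$,
and affine in $|z-x_j|$ in between. Then
\begin{equation}\label{heavy}
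\|D\tau_j\|=2.15\,r_j\leq172\,\omega(B_j).
\end{equation}
We define $g=\tilde f\prod_{j\in H}\tau_j$. By \eqref{cover}, the product of the
$\tau_j$ vanishes in a neighborhood of $\C\setminus W$. So $g$ is Lipschitz,
$|g|\leq1$, $g=f$ near $\infty$, and
\begin{equation}\label{Dg}
|Dg|\leq\sum_{j\in H}|D\tau_j|+\sum_{j\in L}w_j,\qquad
w_j:=\chi_{3B_j}\Bigl(|Df_j|+\frac{|f_j-f|}{0.9\,\pi r_j}\Bigr).
\end{equation}

\subsection{Proof of (c)}

Let $j\in L$. By \eqref{rho},
$w_j\leq\bigl(\frac43+\frac2{0.9}\bigr)/(\pi r_j)<3.6/(\pi r_j)$. So
\eqref{pieces} gives
$$\int_{\C\setminus K}w_j\,dm\leq180\,\omega(B_j).$$
Now (c) follows from \eqref{cover}, \eqref{heavy} and \eqref{Dg}.

\subsection{Proof of (d)}

Fix $j\in L$, and write $r=r_j$ and $\rho=\rho_r$. Let $b\in C_c^\infty(3B_j)$,
with $|b|\leq1$. We apply \eqref{loc} twice, with $R=4r$.

First, $\int b\,Df_j\,dm=-\int f\,D\vphi\,dm$ for $\vphi=b*\rho$. This function
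is supported on $\Delta_j$ and satisfies $|\vphi|\leq1$ and
$|D\vphi|\leq4/(3\pi r)$. Taking the supremum over $b$,
$$\int_{3B_j}|Df_j|\,dm\leq\Bigl(1+\frac{32}3\Bigr)\gamma(E\cap\Delta_j).$$
Next, $\int b\,(f_j-f)\,dm=\int f\,D\vphi\,dm$ for
$\vphi=b*(\CC\rho-\frac1z)$, because $D\vphi=b*\rho-b$. By \eqref{rho}, this
function is also supported on $\Delta_j$, with $|\vphi|\leq16\pi r/15$ and
$|D\vphi|\leq2$. Hence
$$\int_{3B_j}|f_j-f|\,dm\leq
\Bigl(\frac{16}{15}+16\Bigr)\pi r\,\gamma(E\cap\Delta_j).$$
Since $\frac{35}3+\frac{256}{13.5}<31$, we obtain
$\int w_j\,dm\leq31\,\gamma(E\cap\Delta_j)$. Together with \eqref{cover},
\eqref{heavy} and \eqref{Dg}, this proves (d) and completes the proof of the
Second Main Lemma.

\section{The proof of Theorem \ref{main}}\label{proof}

Let $\mathcal K_n$ be the class of unions of at most $n$ compact convex sets. It
is stable under intersection with closed discs. Let $A_n$ be the least constant
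such that $\gamma\leq A_n\gamma_+$ on $\mathcal K_n$.

This constant is finite. Indeed, let $d$ be the largest diameter of the convex
sets that form $E\in\mathcal K_n$. Then $E$ is covered by $n$ closed discs of
radius $d$, and so $\gamma(E)\leq nd$ by Cauchy's formula. On the other hand, $E$
contains a segment of length $d$. The measure $\pi^{-1}\sqrt{1-x^2}\,dx$ on
$[-1,1]$ has mass $1/2$, and its Cauchy transform $z-\sqrt{z^2-1}$ is bounded by
$1$. Hence $\gamma_+(E)\geq d/4$, and $A_n\leq4n$.

Take $E\in\mathcal K_n$, $s>\gamma_+(E)$, and a function $f$ competing for
$\gamma(E)$. Let $K$, $\Delta_j$ and $g$ be given by the Second Main Lemma. Since
$E\cap\Delta_j\in\mathcal K_n$, properties (b) and (d) give
$$\|Dg\|\leq(15500\,A_n+172)\,s.$$
Let $\psi$ be given by the First Main Lemma for the set $K$, with $1.62\,s$ in
place of $s$. By \eqref{basic},
\begin{align*}
|f'(\infty)|&\leq\|D\psi\|+1.4\int_{\C\setminus K}|Dg|\,dm+e^{-12}\|Dg\|\\
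&\leq340.2\,s+252\,s+e^{-12}(15500\,A_n+172)\,s\\
&\leq(593+A_n/10)\,s.
\end{align*}
Thus $A_n\leq593+A_n/10$. As $A_n$ is finite, $A_n<700$ for every $n$.

Now let $E$ be any compact set, and let $E_k$ be the union of the closed dyadic
squares of side $2^{-k}$ that meet $E$. Choose positive measures $\mu_k$ on $E_k$
with $\|\CC\mu_k\|_\infty\leq1$ and $\|\mu_k\|\geq\gamma_+(E_k)-1/k$. Their
masses are bounded, by \eqref{growth}, so a subsequence converges weakly to a
measure $\mu$ supported on $E$. By \eqref{fub}, $\|\CC\mu\|_\infty\leq1$. Since
$\gamma(E)\leq\gamma(E_k)\leq700\,\gamma_+(E_k)$, we have
$$\gamma(E)\leq700\,\mu(E)\leq700\,\gamma_+(E).$$
This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{curv}]
The measure $\mu$ just constructed satisfies \eqref{growth}. By \eqref{mv}, its
mollifications have curvature at most $6\mu(E)$. The same bound holds for $\mu$,
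because $c(x,y,z)^2$ is lower semicontinuous.
\end{proof}

\section{The proof of Theorem \ref{real}}\label{secreal}

Let $\Gamma(x)=\log|x|$ if $n=2$, and $\Gamma(x)=|x|^{2-n}/(2-n)$ if $n\geq3$.
Thus $\nabla\Gamma=x/|x|^n$, and $\Delta\Gamma=c_n\delta_0$ with $c_n>0$. Let $T$
be a real distribution competing for $\kappa(E)$. We may assume that
$a=\langle T,1\rangle>0$. Then $u=\Gamma*T$ is a $1$-Lipschitz function, harmonic
outside $E$, and
$$u(x)=a\,\Gamma(x)+O(|x|^{1-n})\qquad\text{as }x\to\infty.$$

Let $\mathcal F$ be the family of continuous subharmonic functions $w\leq u$ on
$\R^n$. For $C$ large enough it contains the function
$$w_0=a\max(\Gamma,0)-C\quad(n=2),\qquad w_0=C\max(\Gamma,-1)\quad(n\geq3).$$
Put $v=\sup\{w:w\in\mathcal F\}$, so that $w_0\leq v\leq u$.

If $w\in\mathcal F$ and $y\in\R^n$, then $w(\cdot+y)-|y|\in\mathcal F$, because
$u$ is $1$-Lipschitz. Hence $v(x+y)-|y|\leq v(x)$. That is, $v$ is $1$-Lipschitz.
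It also inherits the sub-mean value inequality, so $v\in\mathcal F$.

Take a closed ball disjoint from $E$, and replace $v$ inside it by the Poisson
integral of its boundary values. The new function is continuous, subharmonic and
at least $v$. It is at most $u$, because $u$ is harmonic in the ball. So it
coincides with $v$. Therefore $v$ is harmonic outside $E$, and $\Delta v=c_n\mu$
for a positive measure $\mu$ supported on $E$.

The function $v-\Gamma*\mu$ is harmonic on $\R^n$ and grows at most
logarithmically, so it is constant. Thus $|\nabla\Gamma*\mu|=|\nabla v|\leq1$
a.e., and $\mu(E)\leq\kappa_+(E)$.

If $n=2$, then $v=a\log|x|+O(1)$ at $\infty$, and so $\mu(E)=a$. If $n\geq3$,
then $v$ tends to $0$ at $\infty$, and so $\Gamma*\mu=v\leq u$. Dividing by
$\Gamma(x)<0$ and letting $x\to\infty$, we get $\mu(E)\geq a$. In both cases
$a\leq\kappa_+(E)$. Hence $\kappa(E)\leq\kappa_+(E)$, and the converse inequality
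is trivial. \qed

\section{The proof of Theorem \ref{lower}}\label{seclower}

The sets will be clouds of short segments, each one perpendicular to the mean
field produced by the others.

\subsection{The sets $E_N$}

Fix $0<\delta<1$. The implicit constants below depend on $\delta$, and $o(1)$
refers to $N\to\infty$. Let $\mathcal A=\{\delta\leq|z|\leq1\}$ and
$$p(z)=\frac{\sqrt3}{4\pi|z|}\,\chi_{\mathcal A}(z).$$
The mass of $p$ in $B(0,r)$ is $\frac{\sqrt3}2(r-\delta)$ for
$\delta\leq r\leq1$. Since $p$ is radial, $|\CC p|\leq\sqrt3/2$.

Consider the closed squares $Q\subset\mathcal A$ of the standard grid of side
$1/N$, and let $z_Q$ be the center of $Q$. Put $\gamma_Q=p(z_Q)/N^2$. Let $L_Q$
be the closed segment of length $4\gamma_Q$ which is centered at $z_Q$ and
perpendicular to the radius through $z_Q$. Recall that $\gamma(L_Q)=\gamma_Q$.
For large $N$, $L_Q$ lies in the interior of $Q$. We set $E_N=\bigcup_QL_Q$.

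Suppose that we are given numbers $0\leq a_Q\leq CN^{-2}$ and functions $v_Q$
such that
\begin{equation}\label{exp}
v_Q(z)=\frac{a_Q}{z-z_Q}+O\Bigl(\frac{N^{-4}}{|z-z_Q|^2}\Bigr)
\qquad\text{for }|z-z_Q|\geq\frac1{2N},
\end{equation}
and that $\sum_Qa_Q\delta_{z_Q}$ converges weakly to $\mu$ along a sequence of
values of $N$. Then $\mu$ has bounded density, and along this sequence
\begin{equation}\label{field}
\sum_{Q'\neq Q}v_{Q'}(z)=\CC\mu(z_Q)+o(1)\qquad
\text{uniformly in $Q$ and $z\in Q$.}
\end{equation}
Indeed, the error terms in \eqref{exp} add up to $O(N^{-2}\log N)$. The terms
$a_{Q'}/(z-z_{Q'})$ with $|z-z_{Q'}|<t$ contribute $O(t+1/N)$. If the kernel is
truncated continuously at distance $t$, the resulting sums converge uniformly in
$z$, by weak convergence and equicontinuity. It remains to let $t\to0$.

\subsection{A lower bound for $\gamma(E_N)$}

Let $f_Q$ be the conformal map of the exterior of $L_Q$ onto the unit disc with
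$f_Q(\infty)=0$ and $f_Q'(\infty)=\gamma_Q$. Put $X_Q=\frac23\,\CC p(z_Q)$. Then
$|X_Q|^2\leq1/3$, and so $t_Q:=\frac23/(1-|X_Q|^2)\leq1$. Define
$$v_Q=\frac{X_Q+t_Qf_Q}{1+\overline{X_Q}\,t_Qf_Q}-X_Q.$$
We have $|X_Q+v_Q|\leq1$, and \eqref{exp} holds with $a_Q=\frac23\gamma_Q$, by
Cauchy's estimates. Here $\mu=\frac23p$. By \eqref{field}, the function
$\sum_Qv_Q$ is bounded by $1+o(1)$ on each set $Q\setminus L_Q$. By the maximum
principle, the same bound holds on $\C\setminus E_N$. Therefore
\begin{equation}\label{low}
\liminf_{N\to\infty}\gamma(E_N)\geq\frac23\|p\|=\frac{1-\delta}{\sqrt3}.
\end{equation}

\subsection{An upper bound for $\gamma_+(E_N)$}

Let $\mu_N$ be positive measures on $E_N$ with $\|\CC\mu_N\|_\infty\leq1$. Now
take $a_Q=\mu_N(L_Q)$ and $v_Q=\CC(\mu_N|L_Q)$. By \eqref{growth},
$a_Q\leq2\gamma_Q$, and \eqref{exp} holds. Let $\mu$ be the weak limit of any
convergent subsequence of $\mu_N$. We will show that $\|\mu\|\leq1/2$.

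Fix $Q$, and put $e=z_Q/|z_Q|$. By \eqref{field} and the maximum principle,
$|\CC\mu(z_Q)+v_Q|\leq1+\eta$ on the whole exterior of $L_Q$, where $\eta=o(1)$
does not depend on $Q$. Set
$$V(\zeta)=\frac{ie\,v_Q(z_Q+ie\zeta)}{1+\eta},\qquad
Y=\frac{ie\,\CC\mu(z_Q)}{1+\eta}.$$
Then $V$ is the Cauchy transform of a positive measure on a real segment, so
$V(\bar\zeta)=\overline{V(\zeta)}$. Hence both $|Y+V|\leq1$ and
$|\overline Y+V|\leq1$. If $a_Q>0$, it follows that $\re Y+V$ maps the exterior
of the segment, including $\infty$, into the lens
$$\Lambda=\{w:|w+iy|<1,\ |w-iy|<1\},\qquad y=\operatorname{Im}Y.$$
Write $|y|=\cos\alpha$, with $0\leq\alpha\leq\pi/2$. The lens has vertices
$\pm\sin\alpha$ and angles $2\alpha$, and
$\bigl(\frac{\sin\alpha+w}{\sin\alpha-w}\bigr)^{\pi/2\alpha}$ maps it onto a
half-plane. So its conformal radius at a real point $w$ is
$$\frac{2\alpha}\pi\,\frac{\sin^2\alpha-w^2}{\sin\alpha}\leq
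\frac2\pi\,\alpha\sin\alpha=:R(y).$$
Composing with a Riemann map of $\Lambda$ that sends $\re Y$ to $0$, and using
the definition of $\gamma(L_Q)$, we obtain
\begin{equation}\label{lens}
a_Q\leq(1+\eta)\,R(y)\,\gamma_Q.
\end{equation}
This is also true if $a_Q=0$.

For $0<y<1$, the derivative $R'(y)=-\frac2\pi(1+\alpha\cot\alpha)$ is negative
and decreasing in $y$. Thus the even function $R$ is concave on $[-1,1]$. Since
$R(1/2)=1/\sqrt3$,
$$R(y)\leq\frac1{\sqrt3}-q\Bigl(y-\frac12\Bigr),\qquad q:=-R'(1/2)>0.$$
Notice that $(1+\eta)y=\re(e\,\CC\mu(z_Q))$. Passing to the limit in
\eqref{lens}, we see that the density of $\mu$ is at most
$$p(z)\Bigl[\frac1{\sqrt3}-q\Bigl(\re\frac{z\,\CC\mu(z)}{|z|}-\frac12\Bigr)\Bigr]
\qquad\text{a.e.}$$
Let $M(r)=\mu(B(0,r))$. The mean of $z\,\CC\mu(z)/|z|$ over the circle $|z|=r$ is
$M(r)/r$. So the Lipschitz function $M$ satisfies
$$M'(r)\leq\frac12-q_1\Bigl(\frac{M(r)}r-\frac12\Bigr)\qquad
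\text{for a.e. }r\in(\delta,1),$$
where $q_1=\sqrt3\,q/2$. This means that $r^{q_1}(M(r)-r/2)$ is non-increasing on
$[\delta,1]$. It is negative at $r=\delta$, so $\|\mu\|=M(1)\leq1/2$.

We have proved that $\limsup_N\gamma_+(E_N)\leq1/2$. By \eqref{low}, any constant
$A$ for which \eqref{tolsa} holds on the sets $E_N$ satisfies
$A\geq2(1-\delta)/\sqrt3$. Letting $\delta\to0$ gives Theorem \ref{lower}. \qed

\end{document}
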